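\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainteo}{Theorem}
\renewcommand{\themainteo}{\Alph{mainteo}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{obs}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sys}{\mathrm{Sys}}
\newcommand{\nSys}{\mathrm{Sys}^{\mathrm{nor}}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Local isosystolic inequalities in projective spaces]{Balanced forms, Crofton formulas and local isosystolic inequalities in projective spaces}
\author{Claude}
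\date{Autonomous unpublished manuscript}

\begin{abstract}
The $2$-systole of $\C P^n$ is the least area of a homologically non-trivial $2$-cycle. We prove that, for every $n\geq 2$, the Fubini-Study metric is a local maximum of the volume-normalized $2$-systole among all Riemannian metrics, with equality exactly at the almost Kähler metrics. For $n=2$ this is a theorem of Gromov. The proof rests on a Crofton formula, which represents every balanced form near the standard one as a positive average of pseudo-holomorphic lines. The inequality holds in a $C^\infty$-neighborhood and fails in every $C^{1,\nu}$-neighborhood, $\nu<1$. We then determine, for all real, complex, quaternionic and octonionic projective spaces and all their systoles, whether the canonical metric is a local maximum. This settles the local form of a problem of Berger.
\end{abstract}

\maketitle

\section{Introduction}

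Let $(M^N,g)$ be a closed Riemannian manifold. Its \textit{$m$-systole} $\Sys_m(M,g)$ is the infimum of the volumes of its homologically non-trivial $m$-cycles, and its \textit{normalized $m$-systole} is
$$\nSys_m(M,g)=\frac{\Sys_m(M,g)}{\vol(M,g)^{m/N}}.$$
We use $\Z_2$ coefficients on real projective spaces and integer coefficients otherwise. P. M. Pu proved that the round metric maximizes $\nSys_1$ on $\R P^2$ (\cite{Pu}). M. Berger introduced the higher systoles and asked whether the canonical metrics of the other projective spaces are extremal in the same way (\cite{Berger72}).

For the complex, quaternionic and octonionic spaces the global answer is negative, because their normalized systoles are unbounded (\cite{KatzSuciu}). There is a sharp global inequality on $\C P^n$, due to M. Gromov, but it concerns the \textit{stable} $2$-systole, which is defined with real cycles and can be much smaller (\cite[Theorem 4.36]{Gromov99}). For the systole itself, the question that remains is whether the canonical metrics are \textit{local} maxima. Gromov answered it for $\C P^2$ with the theory of pseudo-holomorphic curves. We quote the statement in the form given in \cite{Junior23}.

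\begin{mainteo}[Gromov-Berger, {\cite[\S0.2.B]{Gromov85}}, see also \cite{Berger93}]\label{thmA}
Every metric $g$ on $\C P^2$ that is sufficiently $C^\infty$-close to the Fubini-Study metric satisfies $\nSys_2(\C P^2,g)\leq \nSys_2(\C P^2,g_{FS})$, and equality characterizes the almost Kähler metrics.
\end{mainteo}

In $\C P^n$ one may regard this as a statement about cycles of codimension two or about cycles of dimension two. The first generalization is false (\cite{Gromov96}). L. L. Junior showed that, among balanced metrics, the Kähler metrics are in fact local \textit{minima} of the normalized codimension two systole, and related this to Zoll families of minimal submanifolds (\cite{Junior23}, see also \cite{Junior25}). To our knowledge the second generalization has been open for every $n\geq3$. Our main result is that it is true.

Dimension four is special because there the harmonic $2$-form of a metric close to $g_{FS}$ is self-dual and nowhere zero. The metric is therefore conformal to an almost Kähler one, and only a conformal factor has to be averaged over a family of curves. For $n\geq3$ there is no such reduction. Moreover, averaging the areas of lines with the invariant measure produces the arithmetic mean of the eigenvalues of a Hermitian metric, whereas the volume involves their geometric mean. This comparison goes in the wrong direction.

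We get around this by adapting both the curves and the measure to the metric. An $n$-harmonic $2$-form of $g$ determines an almost complex structure $J$ and a closed positive form $\Psi$ of type $(n-1,n-1)$, that is, a \textit{balanced form}. Its mass satisfies the sharp bound. We then prove that $\Psi$ is a positive average of $J$-holomorphic lines, so one of these lines satisfies the same bound.

We also treat all the other cases of Berger's local problem. The answer depends on the field and on the dimension of the cycles. The systoles of $\R P^n$ in codimension at least two are locally maximized by the round metric. On $\HH P^n$ and $\OO P^2$, no systole is locally maximized by the canonical metric.

Section \ref{sec:results} contains the precise statements and their relation to earlier work. The Crofton formula is proved in Section \ref{sec:crofton} and applied to the $2$-systole in Section \ref{sec:two}. Section \ref{sec:real} deals with real projective spaces. In Section \ref{sec:increase} we construct deformations that increase the normalized systole in the remaining cases. An appendix collects the facts about minimizing cycles that we use.

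\section{Main Results}\label{sec:results}

All metrics are smooth. Unless another topology is named, closeness and convergence refer to the $C^\infty$-topology. We write $J_0$ for the complex structure of $\C P^n$ and $\Omega$ for the Kähler form of $g_{FS}$, scaled so that lines have area one. Thus $\vol(\C P^n,g_{FS})=1/n!$. A metric $g$ is \textit{almost Kähler} if $g(J\cdot,\cdot)$ is a closed $2$-form for some $g$-orthogonal almost complex structure $J$.

\subsection{The $2$-Systole of $\C P^n$}

\begin{mainteo}\label{thmB}
Let $n\geq2$. There is a neighborhood $\mathcal U$ of $g_{FS}$ in the space of all Riemannian metrics on $\C P^n$ such that, for each $g\in\mathcal U$, some embedded sphere $\Sigma$ isotopic to a line satisfies
$$\mathrm{area}_g(\Sigma)^n\leq n!\,\vol(\C P^n,g).$$
In particular,
$$\nSys_2(\C P^n,g)\leq\nSys_2(\C P^n,g_{FS})=(n!)^{1/n}.$$
Equality holds in the last inequality if and only if $g$ is almost Kähler.
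\end{mainteo}

Thus, near $g_{FS}$, Gromov's stable inequality holds for the unstable systole with the same constant.

\subsection{A Crofton Formula for Balanced Forms}

Let $G$ be the Grassmannian of lines in $\C P^n$, with its invariant probability measure $dL$. If an almost complex structure $J$ is close to $J_0$, each line $L$ deforms to a $J$-holomorphic sphere $\Sigma^J_L$ (Lemma \ref{lines}). Any average of these spheres is a closed current that vanishes on the $J$-anti-invariant $2$-forms. Near the standard form, these two conditions are also sufficient.

\begin{mainteo}\label{thmC}
Let $n\geq2$, let $J$ be close to $J_0$, and let $\Psi$ be a closed real form of type $(n-1,n-1)$ with respect to $J$ that is close to $\Omega^{n-1}$. Then there is a smooth positive function $f$ on $G$ such that, for every $2$-form $\alpha$,
\begin{equation}\label{crofton}
\int_{\C P^n}\alpha\wedge\Psi=\int_G\Big(\int_{\Sigma^J_L}\alpha\Big)f(L)\,dL .
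\end{equation}
\end{mainteo}

No integrability of $J$ is assumed. In particular, the theorem applies to $\Psi=\eta^{n-1}$ whenever $\eta$ is the fundamental form of a balanced almost Hermitian structure close to the standard one.

Perturbed Radon transforms were used by Gromov for inequalities within a conformal class (\cite[\S4.A.2]{Gromov96}), and by Ambrozio-Marques-Neves to construct Zoll families (\cite{AMN}). Here the transform acts on forms and has an infinite-dimensional kernel that moves with $J$. We use the pseudodifferential nature of the normal operator, which goes back to Guillemin (\cite{GS}), and we complete it to an elliptic operator as Stefanov and Uhlmann do in tensor tomography (\cite{SU}).

\subsection{The Role of the Topology}

The neighborhood in Theorem \ref{thmB} can be taken in the $C^r$-topology for some finite $r=r(n)$. We do not determine the least such $r$, but it is at least two, already in Theorem \ref{thmA}.

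\begin{mainteo}\label{thmD}
Let $n\geq2$ and $0<\nu<1$. Every $C^{1,\nu}$-neighborhood of $g_{FS}$ contains a $J_0$-Hermitian metric $g$ with $\nSys_2(\C P^n,g)>\nSys_2(\C P^n,g_{FS})$.
\end{mainteo}

\subsection{Berger's Local Problem}

Let $\K\in\{\R,\C,\HH,\OO\}$ and $d=\dim_\R\K$. Let $n\geq2$, with $n=2$ if $\K=\OO$. The non-trivial intermediate systoles of $\K P^n$ have dimension $dk$, where $1\leq k\leq n-1$.

\begin{mainteo}\label{thmE}
The canonical metric $g_0$ of $\K P^n$ is a local maximum of $\nSys_{dk}$ if and only if one of the following holds:
\begin{enumerate}[label=\alph*)]
\item $\K=\R$, and $k=1$ or $k\leq n-2$;
\item $\K=\C$ and $k=1$.
\end{enumerate}
In case a), the only nearby metrics with the same normalized systole are the round ones. In every case not covered by a) or b), there are a smooth family of metrics $g_t$ through $g_0$ and a constant $c>0$ such that, for small $t$,
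\begin{equation}\label{growth}
\nSys_{dk}(\K P^n,g_t)\geq(1+ct^2)\,\nSys_{dk}(\K P^n,g_0).
\end{equation}
\end{mainteo}

Besides the theorems of Pu and Gromov above, the following cases were known. Local maximality for $\nSys_1$ on $\R P^n$ follows from the work of Abbondandolo and Benedetti (\cite{AB}), which was preceded by \cite{APB}. Its failure for $\nSys_2$ on $\R P^3$ is seen on the Berger metrics (\cite{AM}; see \cite{Wheeler} for these metrics in higher dimensions). Its failure for $\K=\C$ and $k\geq2$ goes back to Gromov (\cite{Gromov96}). Bangert, Katz, Shnider and Weinberger proved that the canonical metric of $\HH P^2$ is not a global maximum even of the stable ratio (\cite{BKSW}), by a homotopy-theoretic construction that does not produce nearby metrics.

\section{Integral Geometry of Pseudo-Holomorphic Lines}\label{sec:crofton}

\subsection{Preliminaries}

In this section $M=\C P^n$ with $n\geq2$, and norms and adjoints refer to $g_{FS}$. Put $F=\{(L,x)\in G\times M:x\in L\}$. For every $2$-form $\alpha$,
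\begin{equation}\label{standard}
\int_G\Big(\int_L\alpha\Big)dL=\int_M\alpha\wedge\Omega^{n-1}.
\end{equation}
Indeed, both sides are unchanged if $\alpha$ is replaced by its average over $U(n+1)$, which is a multiple of $\Omega$.

The next lemma is standard (\cite{Gromov85}, \cite[Chapter 3]{MS}).

\begin{lema}\label{lines}
For $J$ close to $J_0$ there is a smooth map $e_J:F\to M$ such that each $e_J(L,\cdot)$ embeds $L$ onto a $J$-holomorphic sphere $\Sigma_L^J$, preserving orientation. Moreover $e_{J_0}(L,x)=x$, and $e_J\to e_{J_0}$ as $J\to J_0$.
\end{lema}

\begin{proof}
The graph $\exp(v)$ of a small section $v$ of the normal bundle $N_L$ is $J$-holomorphic exactly when $v$ solves a non-linear Cauchy-Riemann system. Its linearization at $(J_0,0)$ is the operator $\bar\partial$ of $N_L\cong\mathcal O(1)^{n-1}$, which is onto because $H^1(L,N_L)=0$. The implicit function theorem gives a unique small solution $v_{J,L}$ that is $L^2$-orthogonal to $H^0(L,N_L)$, uniformly in $L$. By elliptic regularity it is smooth, depends smoothly on $L$, and tends to zero with all its derivatives as $J\to J_0$. Set $e_J(L,x)=\exp_x v_{J,L}(x)$.
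\end{proof}

We define the \textit{Radon transform} $R_J$ and the \textit{normal operator} $N_J$ on $2$-forms by
$$R_J\alpha(L)=\int_{\Sigma^J_L}\alpha,\qquad \langle N_J\alpha,\beta\rangle_{L^2}=\int_G R_J\alpha\cdot R_J\beta\;dL.$$

\subsection{The Normal Operator}

For a non-zero covector $\xi$, let $H_\xi$ be the complex hyperplane contained in $\ker\xi$. For a complex line $P\subset T_xM$, let $\alpha(P)$ be the value of $\alpha$ on the unit bivector $\tau_P$ of $P$.

\begin{prop}\label{normal}
For $J$ close to $J_0$, the operator $N_J$ is pseudodifferential of order $-2$. Furthermore:
\begin{enumerate}[label=\alph*)]
\item As $J\to J_0$, its local symbols converge in $S^{-2}_{1,0}$ and its kernel converges smoothly off the diagonal. In particular $N_J\to N_{J_0}$ in the operator norm $H^s\to H^{s+2}$, for every $s$.
\item The principal symbol $\sigma$ of $N_{J_0}$ satisfies
$$\langle\sigma(\xi)\alpha,\alpha\rangle=c\,|\xi|^{-2}\int_{P\subset H_\xi}\alpha(P)^2\,dP,$$
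where $c>0$ and $dP$ is the invariant probability measure on the complex lines of $H_\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the $4n$-manifold $Z=\{(L,x,y):x,y\in L\}$ and the map
$$\varepsilon_J:Z\to M\times M,\qquad\varepsilon_J(L,x,y)=(e_J(L,x),e_J(L,y)).$$
Let $a_J(L,x)$ be the image under $d(e_J(L,\cdot))$ of the unit bivector of $L$ at $x$. By definition, the Schwartz kernel of $N_J$ is the push-forward under $\varepsilon_J$ of the smooth tensor-valued density $a_J(L,x)\otimes a_J(L,y)\,dx\,dy\,dL$.

Introducing polar coordinates around $\{x=y\}$ in $Z$ and in $M\times M$ gives compact manifolds with boundary $\widehat Z$ and $\widehat{M^2}$. If $y=\exp_x(r\theta)$, with $\theta$ a unit vector tangent to $L$, then in a chart of $M$
$$e_J(L,y)-e_J(L,x)=r\,w_J(L,x,r,\theta).$$
Here $w_J$ is smooth up to $r=0$ and does not vanish, because $e_J(L,\cdot)$ is an embedding. Hence $\varepsilon_J$ lifts to a smooth boundary-preserving map $\hat\varepsilon_J:\widehat Z\to\widehat{M^2}$, and $\hat\varepsilon_J\to\hat\varepsilon_{J_0}$ as $J\to J_0$.

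The map $\hat\varepsilon_{J_0}$ is a diffeomorphism. In the interior this holds because two distinct points determine a line. Near the boundary, a unit tangent vector determines a line and lines are totally geodesic, so the map is the identity in the coordinates $(x,r,\theta)$. Consequently $\hat\varepsilon_J$ is a diffeomorphism for $J$ close to $J_0$, and the inverses converge as well.

The measure on $\widehat Z$ vanishes to order one at the boundary, and the measure on $\widehat{M^2}$ vanishes to order exactly $2n-1$. So the kernel of $N_J$ is smooth off the diagonal, and in a chart, with $z=y-x$, it has the form
$$K_J(x,z)=|z|^{2-2n}A_J\big(x,|z|,z/|z|\big),$$
where $A_J$ is smooth up to $|z|=0$ and $A_J\to A_{J_0}$. After a cutoff, write
$$K_J=\sum_{j\geq0}2^{j(2n-2)}k_j(x,2^jz),$$
with the $k_j$ supported in a fixed annulus and bounded in $C^\infty$. The symbol is the Fourier transform in $z$, namely $\sum_j2^{-2j}\hat k_j(x,2^{-j}\xi)$. It lies in $S^{-2}_{1,0}$, and each of its seminorms is controlled by finitely many derivatives of $A_J$. The same estimate for $A_J-A_{J_0}$, together with the Sobolev continuity of pseudodifferential operators (\cite[\S18.1]{Hormander}), proves a).

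Replacing $A_{J_0}$ by its value at $|z|=0$ changes the symbol by an element of $S^{-3}_{1,0}$. The resulting homogeneous kernel on $T_xM$ is a positive multiple of $\int(\tau_P\otimes\tau_P)\,\mathrm{Leb}_P\,dP$, where $P$ runs over all complex lines and $\mathrm{Leb}_P$ is the Lebesgue measure of $P$. The Fourier transform of $\mathrm{Leb}_P$ is a positive multiple of $\delta(\xi|_P)$. The equation $\xi|_P=0$ cuts out transversally the set of lines of $H_\xi$, on which the stabilizer of $\xi$ acts transitively. This gives b).
\end{proof}

\subsection{The Kernel of the Standard Radon Transform}

\begin{prop}\label{injective}
Let $\alpha$ be a smooth real $(1,1)$-form on $(\C P^n,J_0)$ with $\delta\alpha=0$ and $R_{J_0}\alpha=0$. Then $\alpha=0$.
\end{prop}

\begin{proof}
We first show that $R_{J_0}\alpha=0$ implies $dd^c\alpha=0$.

Suppose $n=2$ (for this case compare \cite{Junior25}). Primitive $(1,1)$-forms are the anti-self-dual forms. Since $b_2^-(\C P^2)=0$, each of them is the anti-self-dual part of an exact form. Hence $\alpha=u\Omega+(d\beta)^{1,1}$ for a function $u$ and a $1$-form $\beta$. The second term has zero integral on each line, so the same is true of $u$.

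The Radon transform of functions on $\C P^2$ is injective (\cite{Helgason}). In fact, $L^2(\C P^2)$ is the sum of the inequivalent irreducible $U(3)$-modules generated by the functions $(z_0\bar z_1)^l/|z|^{2l}$, and each of these functions has positive integral on the line $z_0=z_1$. Therefore $u=0$, and
$$dd^c\alpha=dd^c(\partial\beta^{0,1}+\bar\partial\beta^{1,0})=0.$$

For general $n$, apply this to the restriction of $\alpha$ to each projective plane. The $(2,2)$-form $dd^c\alpha$ then vanishes on all complex tangent $2$-planes, and so it is zero.

Finally, $*\alpha$ is a closed real $(n-1,n-1)$-form. By the $dd^c$-lemma, $*\alpha=c\,\Omega^{n-1}+dd^c\gamma$ for some $c\in\R$ and some form $\gamma$. Using \eqref{standard},
$$\|\alpha\|^2_{L^2}=c\int_M\alpha\wedge\Omega^{n-1}+\int_M dd^c\alpha\wedge\gamma=0.\qedhere$$
\end{proof}

\subsection{The Crofton Formula}

\begin{proof}[Proof of Theorem \ref{thmC}]
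Let $\Lambda=(1+\Delta)^{1/2}$, where $\Delta$ is the Hodge Laplacian, and let $\Pi_J\gamma=\frac12(\gamma-\gamma(J\cdot,J\cdot))$. For a $1$-form $\beta$ and a $2$-form $\gamma$, set
$$E_J(\beta,\gamma)=d\Lambda^{-2}\beta+\Pi_J\Lambda^{-1}\gamma.$$
The spheres $\Sigma^J_L$ are closed and $J$-holomorphic, so $R_JE_J=0$. Consider the self-adjoint operator of order $-2$
$$P_J=N_J+E_JE_J^*=N_J+d\Lambda^{-4}\delta+\Pi_J\Lambda^{-2}\Pi_J^*.$$

\textit{The operator $P_{J_0}$ is elliptic.} Its principal symbol is a sum of three non-negative terms. Suppose that all three vanish on $\alpha$ at $\xi\neq0$. By the third, $\alpha$ has type $(1,1)$. By the second, the contraction of $\alpha$ with $\xi^\sharp$ is zero, and hence so is its contraction with $J_0\xi^\sharp$. By Proposition \ref{normal} b), $\alpha$ vanishes on all complex lines of $H_\xi$. Being of type $(1,1)$, it vanishes on $H_\xi$. Thus $\alpha=0$.

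\textit{The operator $P_{J_0}$ is invertible.} If $P_{J_0}\alpha=0$, then $\alpha$ is smooth. Pairing with $\alpha$ gives $R_{J_0}\alpha=0$, $\delta\alpha=0$ and $\Pi_{J_0}\alpha=0$, so $\alpha=0$ by Proposition \ref{injective}. As $P_{J_0}$ is self-adjoint and elliptic, it is an isomorphism $H^s\to H^{s+2}$.

Fix $s>n$, so that $H^s\subset C^0$. By Proposition \ref{normal} a), for $J$ close to $J_0$ the operator $P_J$ is elliptic and is an isomorphism $H^s\to H^{s+2}$, and $P_J^{-1}\to P_{J_0}^{-1}$ in norm.

Define the $2$-form $\tau$ by $\langle\alpha,\tau\rangle_{L^2}=\int_M\alpha\wedge\Psi$. Since $\Psi$ is closed and of type $(n-1,n-1)$, we have $E_J^*\tau=0$. The form $u=P_J^{-1}\tau$ is smooth, and
$$\tau=N_Ju+w,\qquad w=E_JE_J^*u.$$
Now $\langle\tau,w\rangle_{L^2}=0$ because $E_J^*\tau=0$, and $\langle N_Ju,w\rangle_{L^2}=0$ because $R_Jw=0$. Hence $w=0$ and $\tau=N_Ju$. This is formula \eqref{crofton} with $f=R_Ju$.

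It remains to check positivity. For $(J,\Psi)=(J_0,\Omega^{n-1})$, formula \eqref{standard} says that $\tau=N_{J_0}\Omega$. Since $E_{J_0}^*\Omega=0$, in this case $u=\Omega$. Therefore, as $(J,\Psi)\to(J_0,\Omega^{n-1})$, we have $u\to\Omega$ in $H^s$, and $f\to1$ uniformly.
\end{proof}

\section{The $2$-Systole of Complex Projective Space}\label{sec:two}

\subsection{The Local Inequality}

We keep the notation $M=\C P^n$, but norms and Hodge stars now refer to the metric $g$. We represent $[\Omega]$ by an $n$-harmonic form. Forms that minimize $L^p$-norms have been used for stable systoles in \cite{BCIK}.

\begin{lema}\label{nharmonic}
For $g$ close to $g_{FS}$ there is a smooth closed $2$-form $\omega=\omega_g$, cohomologous to $\Omega$, such that $d(|\omega|^{n-2}{*\omega})=0$. Moreover $\omega_g\to\Omega$ as $g\to g_{FS}$.
\end{lema}

\begin{proof}
Consider the following equation for a $1$-form $\beta$:
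$$\delta_g\big(|\Omega+d\beta|^{n-2}(\Omega+d\beta)\big)+d\delta_g\beta=0.$$
It is satisfied by $(g,\beta)=(g_{FS},0)$. The linearization there is $\beta\mapsto\delta(A\,d\beta)+d\delta\beta$, where
$$A\gamma=n^{(n-2)/2}\Big(\gamma+\frac{n-2}{n}\langle\gamma,\Omega\rangle\Omega\Big).$$
Since $A$ is symmetric and positive definite, this operator is self-adjoint and elliptic. Its kernel consists of the harmonic $1$-forms, so it is invertible. The implicit function theorem in Hölder spaces and elliptic regularity give a smooth solution $\beta_g$, which tends to zero as $g\to g_{FS}$. The two terms of the equation are $L^2(g)$-orthogonal, so both vanish. Take $\omega=\Omega+d\beta_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $g$ be close to $g_{FS}$, and let $\omega$ be given by Lemma \ref{nharmonic}. Write $\omega=g(S\cdot,\cdot)$, and put
$$J=S(-S^2)^{-1/2},\qquad\eta=g(J\cdot,\cdot).$$
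Then $J$ is a smooth $g$-orthogonal almost complex structure close to $J_0$. At each point there is a $g$-orthonormal coframe in which
$$\eta=\sum_{i=1}^ne^{2i-1}\wedge e^{2i},\qquad\omega=\sum_{i=1}^n\lambda_i\,e^{2i-1}\wedge e^{2i},\qquad\lambda_i>0.$$
Set
$$V=\vol(M,g),\qquad\mathcal E=\int_M|\omega|^n\,dV_g,\qquad\Psi=\mathcal E^{-1}|\omega|^{n-2}{*\omega}.$$
The form $\Psi$ is closed and has type $(n-1,n-1)$ with respect to $J$. It tends to $\Omega^{n-1}$ as $g\to g_{FS}$. Let $f>0$ be the function given by Theorem \ref{thmC}.

Take $\alpha=\omega$ in \eqref{crofton}. Since $\int_{\Sigma^J_L}\omega=1$ and $\int_M\omega\wedge\Psi=1$, we find that $f\,dL$ is a probability measure.

Next take $\alpha=\eta$, which restricts to the area form of $g$ on each $\Sigma_L^J$. The Cauchy-Schwarz and Hölder inequalities give
\begin{equation}\label{chain}
\begin{aligned}
\int_G\mathrm{area}_g(\Sigma^J_L)\,f\,dL&=\frac1{\mathcal E}\int_M|\omega|^{n-2}\sum_i\lambda_i\;dV_g\\
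&\leq\frac{\sqrt n}{\mathcal E}\int_M|\omega|^{n-1}\,dV_g\leq\sqrt n\,\Big(\frac V{\mathcal E}\Big)^{1/n}.
\end{aligned}
\end{equation}
On the other hand, by the inequality of the arithmetic and geometric means,
$$1=\int_M\omega^n=n!\int_M\lambda_1\cdots\lambda_n\,dV_g\leq n!\,n^{-n/2}\,\mathcal E.$$
So the right-hand side of \eqref{chain} is at most $(n!\,V)^{1/n}$, and some sphere $\Sigma^J_L$ has area at most $(n!\,V)^{1/n}$.

If $\Sys_2(M,g)=(n!\,V)^{1/n}$, then both inequalities in \eqref{chain} are equalities. The first forces $\lambda_1=\dots=\lambda_n$, and the second forces $|\omega|$ to be constant. Hence $\eta$ is a constant multiple of $\omega$, and $(J,g)$ is almost Kähler.

Conversely, let $g\in\mathcal U$ be almost Kähler, with fundamental form in the class $c[\Omega]$. Then $n!\,V=|c|^n$. By Wirtinger's inequality every non-trivial $2$-cycle has area at least $|c|$. So equality holds.
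\end{proof}

\begin{obs}
In the equality case every $\Sigma^J_L$ is calibrated and realizes the systole. The restriction of $\hat\varepsilon_J$ to the boundary shows that each $J$-complex tangent line is tangent to exactly one of these spheres. Thus, in every dimension, the maximizers near $g_{FS}$ carry a Zoll-type family of minimal spheres, as was observed for $n=2$ in \cite{Junior23}.
\end{obs}

\subsection{Failure in the $C^{1,\nu}$-Topology}

We construct a Kähler form $\omega$ for which $\omega^{n-1}$ is not a non-negative average of lines, and then perturb it.

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $s=|z_0|^2/|z|^2$. The push-forward of $\Omega^n$ under $s$ is $n(1-s)^{n-1}ds$. If $L$ is a line and $b=\max_Ls>0$, the push-forward of $\Omega|_L$ is the uniform probability measure on $[0,b]$. Consequently, for every $\Xi\in C_c^\infty((0,1))$ with $\Xi\geq0$,
\begin{equation}\label{positive}
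\int_L\Xi'(s)\,\Omega\geq0\quad\text{for every line }L.
\end{equation}

Fix $\chi\in C_c^\infty(\R)$ equal to one near $0$, and a constant $K>0$. For small $\epsilon>0$ put
$$\omega=\Omega+i\partial\bar\partial\big(Ks^2\chi(s/\epsilon)\big).$$
The function $s$ vanishes quadratically along the hyperplane $z_0=0$. So, as $\epsilon\to0$, the potential is bounded in $C^4$ and tends to zero in $C^0$. By interpolation, $\omega\to\Omega$ in $C^{1,\nu}$. In particular $\omega$ is Kähler for small $\epsilon$.

By $U(1)\times U(n)$-invariance, $\Omega\wedge\omega^{n-1}=u(s)\,\Omega^n$ for some function $u$. The form $i\partial\bar\partial(s^2)$ is $O(s)$, and its trace is a positive multiple of $s$ up to $O(s^2)$. Hence $u(s)=1+c_nKs+O(s^2)$ as $s\to0$, where $c_n>0$ depends only on $n$.

Choose $K>(n-1)/c_n$, and then fix $\epsilon$ so that $\omega$ lies in the interior of the given neighborhood. The function $w(s)=n(1-s)^{n-1}u(s)$ satisfies $w(s)>w(0)$ for small $s>0$. So $w'>0$ on some interval in $(0,1)$. Take $\Xi\geq0$ non-zero and supported in that interval. Then
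$$\int_M\Xi'(s)\,\Omega\wedge\omega^{n-1}=-\int_0^1\Xi\,w'\,ds<0.$$
In view of \eqref{positive}, for small $\kappa>0$ the $(1,1)$-form $\alpha=(\Xi'(s)+\kappa)\Omega$ satisfies
$$\int_L\alpha\geq\kappa\ \text{ for every line }L,\qquad\int_M\alpha\wedge\omega^{n-1}<0.$$

Let $g_t$ be the Hermitian metric with fundamental form $\omega+t\alpha$, and let $g_\omega$ be the one with fundamental form $\omega$. By the second inequality, $\vol(M,g_t)<1/n!$ for small $t>0$. It suffices to show that $\Sys_2(M,g_t)\geq1$ for small $t>0$.

Let $T_t$ realize the systole of $g_t$. By Lemma \ref{convergence}, any sequence $t\to0^+$ has a subsequence along which $T_t$ converges as a varifold to a systolic cycle of $g_\omega$. Up to sign, the limit is calibrated by $\omega$ and has area one. So it is a positive holomorphic cycle of degree one (\cite{HS}), that is, a line $L$. Expanding the mass in $t$,
$$\mathbf M_{g_t}(T_t)=\mathbf M_{g_\omega}(T_t)+t\Big(\int_L\alpha+o(1)\Big)\geq1+t(\kappa+o(1)).$$
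This completes the proof.
\end{proof}

\section{Systoles of Real Projective Space}\label{sec:real}

In this section $g_0$ is the round metric of $\R P^n$ and $1\leq k\leq n-2$. We denote by $G$ the space of linear subspaces $\Sigma\cong\R P^k$, with its invariant probability measure. For a symmetric $2$-tensor $h$, the first variation of the volume of $\Sigma$ is
$$Rh(\Sigma)=\frac12\int_\Sigma\tr_\Sigma h.$$
We show that $Rh$ dominates the quadratic error terms. Interpolation is used in this way in the boundary rigidity problem (\cite{CDS}, \cite{SU}).

\begin{prop}\label{interpolation}
Let $r>2n+k+2$ be an even integer. There is a constant $C$ such that every divergence-free symmetric $2$-tensor $h$ on $\R P^n$ satisfies
$$\|h\|_{C^0}^2\leq C\,\|Rh\|_{L^1(G)}\,\|h\|_{C^r}.$$
\end{prop}

\begin{proof}
On $\R^{n+1}$ put $z=x_0+ix_1$, $w=x_2+ix_3$ and $\theta=z\,dw-w\,dz$. We use two classical facts.

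First, every symmetric $2$-tensor is a sum $\mathcal L_Xg_0+ug_0+h^{TT}$, with $h^{TT}$ trace-free and divergence-free (\cite[4.57]{Besse}).

Second, on $\R P^n$ with $n\geq3$, the tensors $ug_0$ and $h^{TT}$ decompose into the irreducible $O(n+1)$-modules generated, respectively, by
\begin{equation}\label{generators}
\mathrm{Re}(z^l)\,g_0\quad(l=0,2,4,\dots),\qquad\mathrm{Re}(z^{l-2}\theta^2)\quad(l=2,4,\dots).
\end{equation}
These modules are pairwise inequivalent and have dimension at most $C(1+l)^n$. The Lichnerowicz Laplacian acts on each of them by a scalar that is at least $l^2$ (\cite{Boucetta}, \cite{RO}).

Let $p$ be the $L^2$-orthogonal projection onto the divergence-free tensors. It is equivariant, and its kernel consists of the tensors $\mathcal L_Xg_0$. Since each $\Sigma$ is minimal, $R\circ p=R$. Thus a divergence-free tensor is an orthogonal sum $h=\sum_Vh_V$, where $V$ runs over the images under $p$ of the modules \eqref{generators}.

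Let $\rho_V$ be the norm of the functional $h\mapsto Rh(\Sigma)$ on $(V,L^2)$. It does not depend on $\Sigma$. Because $1\leq k\leq n-2$, we can choose $\Sigma$ inside $\{x_1=x_3=0\}$ and containing the $x_0$- and $x_2$-axes. On this $\Sigma$ the tensors \eqref{generators} restrict to
$$x_0^l\,g_0\qquad\text{and}\qquad x_0^{l-2}(x_0\,dx_2-x_2\,dx_0)^2,$$
and both traces are at least $x_0^l$. The tensors \eqref{generators} are uniformly bounded, and $p$ does not increase $L^2$-norms. Hence
$$\rho_V\geq c\int_\Sigma x_0^l\geq c'(1+l)^{-k}.$$
By Schur's orthogonality relations,
$$\frac{\rho_V^2}{\dim V}\|h_V\|^2_{L^2}=\int_GRh\cdot Rh_V\leq\|Rh\|_{L^1}\;\rho_V\|h_V\|_{L^2}.$$
Therefore $\|h_V\|_{L^2}\leq C(1+l)^{n+k}\|Rh\|_{L^1}$.

Applying a power of the Laplacian gives $\|h_V\|_{L^2}\leq C(1+l)^{-r}\|h\|_{C^r}$. By homogeneity we also have $\|h_V\|_{C^0}\leq C(\dim V)^{1/2}\|h_V\|_{L^2}$. Taking the geometric mean of the two bounds for $\|h_V\|_{L^2}$, we obtain
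$$\|h\|_{C^0}\leq C\sum_{l\geq0}(1+l)^{(2n+k-r)/2}\,\big(\|Rh\|_{L^1}\|h\|_{C^r}\big)^{1/2},$$
and the series converges.
\end{proof}

\begin{teo}\label{realmax}
Let $1\leq k\leq n-2$. Every metric $g$ close to $g_0$ satisfies $\nSys_k(\R P^n,g)\leq\nSys_k(\R P^n,g_0)$, with equality only if $g$ is round.
\end{teo}

\begin{proof}
By Ebin's slice theorem (\cite{Ebin}), $g$ is isometric to $g_0+h$, where $h$ is divergence-free and $\|h\|_{C^r}$ is as small as we wish. After rescaling the metric we may also assume that $\int\tr h=0$. Then
$$\vol(g_0+h)\geq\vol(g_0)-C\|h\|_{C^0}^2.$$
The mean of $Rh$ over $G$ is a multiple of $\int\tr h$, so it is zero. Hence $Rh(\Sigma)\leq-\frac12\|Rh\|_{L^1}$ for some $\Sigma$. This subspace is homologically non-trivial, and it realizes the systole of $g_0$ by Lemma \ref{minimizers}. It follows that
$$\Sys_k(g_0+h)\leq\Sys_k(g_0)-\tfrac12\|Rh\|_{L^1}+C\|h\|_{C^0}^2.$$
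By Proposition \ref{interpolation}, the quadratic terms in both estimates can be absorbed when $\|h\|_{C^r}$ is small. We get
$$\nSys_k(g_0+h)\leq\nSys_k(g_0)-c\,\|Rh\|_{L^1}$$
with $c>0$. Equality of the normalized systoles implies $Rh=0$, and then $h=0$ by the same proposition.
\end{proof}

\section{Deformations that Increase the Systole}\label{sec:increase}

Let $M=\K P^n$ carry its canonical metric $g_0$ of diameter $\pi/2$, and let $m=dk\geq2$. We denote by $G$ the manifold of projective subspaces $\Sigma\cong\K P^k$, and by $|\Sigma|$ their common volume. A \textit{$\K$-line} in $T_xM$ is the tangent space of a projective line through $x$.

\subsection{A Second Order Criterion}

Let $g_t$ be a smooth family of metrics through $g_0$. For $\Sigma\in G$ and a small normal field $v$, let $A_\Sigma(t,v)$ be the $g_t$-volume of the graph of $v$ under the exponential map of $g_0$. Write
$$A_\Sigma(t,0)=|\Sigma|+a_1(\Sigma)t+a_2(\Sigma)t^2+O(t^3),\qquad\ell_\Sigma(v)=\partial_t\partial_s\big|_{t=s=0}A_\Sigma(t,sv).$$
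Let $I_\Sigma$ be the second variation form of $\Sigma$ for $g_0$. By Lemma \ref{jacobi}, $I_\Sigma\geq0$ and $\ker I_\Sigma=T_\Sigma G$. Consequently,
\begin{equation}\label{coercive}
I_\Sigma(v,v)\geq c\,\|v\|_{H^1}^2\qquad\text{for }v\perp\ker I_\Sigma.
\end{equation}

\begin{lema}\label{criterion}
Suppose that $a_1\equiv0$. Suppose also that there are constants $0\leq b<a$ such that, for all $\Sigma\in G$ and all $v\perp\ker I_\Sigma$,
$$a_2(\Sigma)\geq a,\qquad\ell_\Sigma(v)^2\leq2b\,I_\Sigma(v,v).$$
Then $\Sys_m(M,g_t)\geq\Sys_m(M,g_0)+(a-b+o(1))\,t^2$.
\end{lema}

\begin{proof}
Let $T_t$ realize the systole of $g_t$. By Lemmas \ref{convergence} and \ref{minimizers}, any sequence $t\to0$ has a subsequence along which $T_t$ is a graph over a fixed element of $G$, with $C^1$-norm tending to zero. Since $\ker I_\Sigma=T_\Sigma G$, the implicit function theorem allows us to move this element to some $\Sigma=\Sigma_t$ such that $T_t$ is the graph of a field $v=v_t\perp\ker I_\Sigma$. We still have $\|v\|_{C^1}\to0$.

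The volume is the integral of a smooth function of $(t,x,v,\nabla v)$, and $\Sigma$ is minimal. Taylor's formula gives
$$A_\Sigma(t,v)=|\Sigma|+a_2(\Sigma)t^2+t\,\ell_\Sigma(v)+\tfrac12I_\Sigma(v,v)+O\big((|t|+\|v\|_{C^1})(t^2+\|v\|^2_{H^1})\big).$$
Put $I=I_\Sigma(v,v)$. By \eqref{coercive} and the hypotheses,
$$A_\Sigma(t,v)-|\Sigma|\geq(a-o(1))t^2-|t|\sqrt{2bI}+\big(\tfrac12-o(1)\big)I\geq(a-b-o(1))t^2.\qedhere$$
\end{proof}

We shall use families of the form $g_t=g_0(e^{th}\cdot,\cdot)$, where $h$ is a trace-free symmetric tensor. They all have the same volume element. Let $B:T\Sigma\to N\Sigma$ be the off-diagonal block of $h$ along $\Sigma$. The logarithm of the determinant of $g_t|_{T\Sigma}$ with respect to $g_0$ is $t\tr_\Sigma h+\frac{t^2}2|B|^2+O(t^3)$. Hence
\begin{equation}\label{coefficients}
a_1(\Sigma)=\frac12\int_\Sigma\tr_\Sigma h,\qquad a_2(\Sigma)=\int_\Sigma\Big(\frac18(\tr_\Sigma h)^2+\frac14|B|^2\Big).
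\end{equation}
Since $\Sigma$ is totally geodesic, varying the first of these integrals in the direction $v$ gives
\begin{equation}\label{mixed}
\ell_\Sigma(v)=\int_\Sigma\Big(\frac12\tr_\Sigma\nabla_vh+\langle B,\nabla v\rangle\Big).
\end{equation}

\subsection{Hyperplanes of $\R P^n$}

Here we use a Killing tensor. These tensors are the infinitesimal version of the metrics with minimal equators studied in \cite{AMN}.

\begin{prop}\label{hyperplanes}
If $\K=\R$ and $k=n-1\geq2$, some smooth family $g_t$ satisfies \eqref{growth}.
\end{prop}

\begin{proof}
Let $\theta=z\,dw-w\,dz$ as in Section \ref{sec:real}, and let $h=\mathrm{Re}(\theta^2)$. The real and imaginary parts of $\theta$ are Killing $1$-forms of the same length. So $h$ is non-zero and trace-free, and $(\nabla_Xh)(X,X)=0$ for all $X$. Polarizing this identity and taking a trace gives $\dv h=0$.

Write locally $v=uN$, where $N$ is a unit normal of $\Sigma$. Then $\tr_\Sigma\nabla_Nh=-(\nabla_Nh)(N,N)=0$. Also $\langle\dv_\Sigma B,N\rangle=(\dv h)(N)-(\nabla_Nh)(N,N)=0$. After an integration by parts, \eqref{mixed} gives $\ell_\Sigma=0$.

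The differential of $a_1$ on $G$ is the restriction of $\ell_\Sigma$ to $T_\Sigma G$, so $a_1$ is constant. Its mean is a multiple of $\int\tr h=0$, and thus $a_1\equiv0$.

Let $q(\Sigma)\geq0$ be the second integral in \eqref{coefficients}. As $\tr_\Sigma h=-h(N,N)$, the smooth function $q$ is not identically zero, so its mean $\bar q$ is positive. The Funk transform is a bijection $C^\infty(\R P^n)\to C^\infty(G)$ that preserves the mean up to a constant factor (\cite{Helgason}). So there is a smooth function $f$ of mean zero with $\frac m2\int_\Sigma f=\bar q-q(\Sigma)$ for all $\Sigma$.

The family $g_t=e^{t^2f}g_0(e^{th}\cdot,\cdot)$ has $a_1\equiv0$, $\ell_\Sigma=0$ and $a_2\equiv\bar q$. Its volume is $\vol(g_0)+O(t^4)$. Apply Lemma \ref{criterion} with $a=\bar q$ and $b=0$.
\end{proof}

\subsection{Oscillating Deformations}

In the remaining cases we use rapidly oscillating tensors. Every subspace gains $\frac14\|B\|^2_{L^2}$ at second order. By bending, it can recover only the part of $B$ that points along the direction of oscillation, which amounts to about $\frac1{2m}\|B\|^2_{L^2}$. The two quantities agree when $m=2$, which is the case of Theorem \ref{thmB}.

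\begin{prop}\label{oscillating}
If $\K\neq\R$ and $m\geq4$, some smooth family $g_t$ satisfies \eqref{growth}.
\end{prop}

\begin{proof}
\textit{Step 1: the amplitudes.} Let $\mathcal S$ be the bundle of symmetric $2$-tensors whose trace on every $\K$-line is zero. It is invariant under the isometry group, and hence parallel. The spaces $T_xM$ and $T_x\Sigma$ are orthogonal sums of $\K$-lines. So a section $h$ of $\mathcal S$ is trace-free, and $\tr_\Sigma h=\tr_\Sigma\nabla_vh=0$. For such $h$, formulas \eqref{coefficients} and \eqref{mixed} become
\begin{equation}\label{reduced}
a_1\equiv0,\qquad a_2(\Sigma)=\frac14\|B\|^2_{L^2(\Sigma)},\qquad\ell_\Sigma(v)=\int_\Sigma\langle B,\nabla v\rangle.
\end{equation}

Some element of $\mathcal S_x$ has a non-zero block $B$. Indeed, $\mathcal S_x$ is the orthogonal complement of the orthogonal projections onto the $\K$-lines. The off-diagonal blocks of these projections are $\K$-linear maps for $\K=\C,\HH$, and maps $y\mapsto ay$ with $a\in\OO$ for $\K=\OO$. They span a space of dimension at most $dk(n-k)$, whereas the space of all blocks has dimension $d^2k(n-k)$. A tensor that has only an off-diagonal block, orthogonal to that span, lies in $\mathcal S_x$.

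Embed $\mathcal S$ isometrically in a trivial bundle and project the standard frame. This gives smooth sections $A_1,\dots,A_q$ with $\sum_j\langle A_j,h\rangle^2=|h|^2$ for all $h\in\mathcal S$. For any linear map $T$ defined on $\mathcal S_x$, the sum $\sum_j|TA_j|^2$ is then the squared Hilbert-Schmidt norm of $T$.

Let $B_j$ be the off-diagonal block of $A_j$ along $\Sigma$. The isometry group acts transitively on the triples $(\Sigma,x,e)$, where $e\in T_x\Sigma$ is a unit vector. So there is a constant $\kappa>0$ such that, for all these triples,
\begin{equation}\label{isotropy}
\sum_j|B_j|^2=\kappa,\qquad\sum_j|B_je|^2=\frac\kappa m.
\end{equation}

\textit{Step 2: the phase.} Let $\mathcal F$ be a finite sum of eigenspaces of the Laplacian of $M$, so large that its restrictions to $\Sigma$ form a space of dimension greater than $\dim G+1$. The functions in $\mathcal F$ that are constant on a given $\Sigma$ form a subspace of codimension greater than $\dim G$. The union of these subspaces over $G$ has measure zero. Hence there is a real-analytic function $\varphi\in\mathcal F$ that is constant on no $\Sigma$.

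By analyticity, $\nabla^\Sigma\varphi\neq0$ almost everywhere on each $\Sigma$. Put $U_\epsilon=\{x\in\Sigma:|\nabla^\Sigma\varphi|\leq\epsilon\}$. The volume $|U_\epsilon|$ is an upper semicontinuous function of $\Sigma$, and it decreases to zero as $\epsilon\to0$. By Dini's theorem the convergence is uniform on $G$.

Let $j\geq1$ be an integer. If a function $w$ on $\Sigma$ vanishes on $U_\epsilon$, an integration by parts along $\nabla^\Sigma\varphi/|\nabla^\Sigma\varphi|^2$ gives
\begin{equation}\label{phase}
\Big|\int_\Sigma w\cos(j\lambda\varphi)\Big|\leq C_\epsilon\,\lambda^{-1}\|w\|_{W^{1,1}}.
\end{equation}
Using a cutoff, we conclude that
\begin{equation}\label{RL}
\int_\Sigma w\cos(j\lambda\varphi)\to0\quad\text{as }\lambda\to\infty,
\end{equation}
uniformly in $\Sigma$ and in $w$ ranging over a bounded subset of $C^1(\Sigma)$. Below, $o(1)$ denotes a quantity that tends to zero as $\lambda\to\infty$, uniformly in $\Sigma$.

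\textit{Step 3: the gain.} Define
$$h=\sqrt2\sum_{j=1}^q\cos(j\lambda\varphi)\,A_j.$$
Expanding the products of cosines and using \eqref{isotropy} and \eqref{RL}, we get $\|B\|^2_{L^2}=\kappa|\Sigma|+o(1)$. Thus $a_2(\Sigma)\geq\kappa|\Sigma|/5$ for large $\lambda$.

\textit{Step 4: the loss.} Since $m\geq4$, we can fix $\epsilon>0$ small and $\Theta>m$ large so that
\begin{equation}\label{choice}
\Big(\frac1m+\sup_{\Sigma\in G}\frac{|U_{2\epsilon}|}{|\Sigma|}\Big)\Big(1-\frac m\Theta\Big)^{-1}<\frac13.
\end{equation}
Let $\chi$ be a smooth function of $|\nabla^\Sigma\varphi|^2$, with values in $[0,1]$, equal to zero on $U_\epsilon$ and to one outside $U_{2\epsilon}$. With $e=\nabla^\Sigma\varphi/|\nabla^\Sigma\varphi|$, set
$$B_j'=\chi\,(B_j-e^\flat\otimes B_je),\qquad B_j''=B_j-B_j'.$$
Decompose $B=B'+B''$ accordingly.

Since $B_j'(\nabla^\Sigma\varphi)=0$, we have $\dv B'=\sqrt2\sum_j\cos(j\lambda\varphi)\dv B_j'$. By \eqref{phase},
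$$\Big|\int_\Sigma\langle B',\nabla v\rangle\Big|=\Big|\int_\Sigma\langle\dv B',v\rangle\Big|\leq o(1)\,\|v\|_{H^1}.$$
By \eqref{isotropy}, the sum $\sum_j|B_j''|^2$ equals $\kappa/m$ outside $U_{2\epsilon}$ and is at most $\kappa$ everywhere. So \eqref{RL} gives
$$\|B''\|^2_{L^2}\leq\kappa\Big(\frac{|\Sigma|}m+|U_{2\epsilon}|\Big)+o(1).$$

Let $v\perp\ker I_\Sigma$. Write $v=v_1+v_2$, where $v_1$ is the component of $v$ in the eigenspaces of $\nabla^*\nabla$ with eigenvalue at most $\Theta$. Then $\|v_1\|_{C^2}\leq C\|v\|_{L^2}$, and \eqref{RL} gives
$$\Big|\int_\Sigma\langle B'',\nabla v_1\rangle\Big|\leq o(1)\,\|v\|_{L^2}.$$
By Lemma \ref{jacobi},
$$\Big(1-\frac m\Theta\Big)\|\nabla v_2\|^2_{L^2}\leq I_\Sigma(v_2,v_2)\leq I_\Sigma(v,v).$$
Combining these estimates with \eqref{coercive}, \eqref{reduced} and \eqref{choice}, we obtain, for large $\lambda$,
$$\ell_\Sigma(v)^2\leq\big(\|B''\|_{L^2}\|\nabla v_2\|_{L^2}+o(1)\|v\|_{H^1}\big)^2\leq\frac{\kappa|\Sigma|}3\,I_\Sigma(v,v).$$

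Fix such a $\lambda$. Lemma \ref{criterion} applies to $g_t=g_0(e^{th}\cdot,\cdot)$ with $a=\kappa|\Sigma|/5$ and $b=\kappa|\Sigma|/6$. The volume of $g_t$ is constant, so \eqref{growth} follows.
\end{proof}

\subsection{The Classification}

\begin{proof}[Proof of Theorem \ref{thmE}]
Case a) is Theorem \ref{realmax} when $k\leq n-2$, and Pu's theorem \cite{Pu} when $n=2$. Case b) is Theorem \ref{thmB}. If $\K=\R$, the only other possibility is $k=n-1\geq2$, which is Proposition \ref{hyperplanes}. If $\K\neq\R$, every other possibility has $dk\geq4$ and is covered by Proposition \ref{oscillating}.
\end{proof}

\appendix

\section{Minimizing Cycles in Projective Spaces}

We take cycles to be integral currents, or flat chains modulo two when $\K=\R$, and write $\mathbf M$ for the mass. By the approximation and compactness theorems (\cite[\S\S4.2, 4.4]{Federer}), this does not change the systole, and the systole is attained. A cycle that attains it is called \textit{systolic}. We use the notation of Section \ref{sec:increase}, allowing also $m=1$.

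\begin{lema}\label{convergence}
Let $g_j\to g$, and let $T_j$ be systolic $m$-cycles for $g_j$. A subsequence converges, as cycles and as varifolds, to a systolic cycle $T$ for $g$. If $T$ is a smooth submanifold of multiplicity one, then along this subsequence the $T_j$ are eventually graphs over $T$, with $C^1$-norm tending to zero.
\end{lema}

\begin{proof}
The systole is continuous in the metric. By compactness, a subsequence converges in the flat topology, and its homology classes are eventually constant. By lower semicontinuity of the mass, the limit is systolic and no mass is lost. This gives varifold convergence. The last assertion follows from the monotonicity formula and Allard's regularity theorem (\cite{Allard}).
\end{proof}

The next result is due to Berger and Fomenko (\cite{Berger72}, \cite{Fomenko}). We recall Fomenko's cone argument, which covers all four fields at once.

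\begin{lema}\label{minimizers}
The systolic $m$-cycles of $(\K P^n,g_0)$ are exactly the subspaces $\Sigma\in G$, with multiplicity one.
\end{lema}

\begin{proof}
Let $T$ be systolic, let $p\in\operatorname{spt}T$, and for $r<\pi/2$ let $T_r$ be the restriction of $T$ to the ball $B_r(p)$. Put $\mu(r)=\mathbf M(T_r)$. Let $W(r)$ be the volume of a ball of radius $r$ in $\K P^k$, so that $W'(r)=c\sin^{m-1}r\cos^{d-1}r$.

For $\rho<r$, consider the radial contraction $\partial B_r(p)\to\partial B_\rho(p)$. It scales by $\sin2\rho/\sin2r$ the $d-1$ directions that lie in the $\K$-line of the radial vector. It scales their orthogonal complement by the smaller factor $\sin\rho/\sin r$. Its Jacobian on an $(m-1)$-plane is therefore at most $W'(\rho)/W'(r)$, with equality only if the plane contains those $d-1$ directions.

Replacing $T_r$ by the cone over $\partial T_r$ does not change the homology class. Hence, for almost every $r$,
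\begin{equation}\label{cone}
\mu(r)\leq\frac{W(r)}{W'(r)}\,\mathbf M(\partial T_r)\leq\frac{W(r)}{W'(r)}\,\mu'(r).
\end{equation}
So $\mu/W$ is non-decreasing. Its limit at zero is the density of $T$ at $p$, which is at least one. Thus $\mathbf M(T)\geq W(\pi/2)=|\Sigma|$. Since each $\Sigma$ is homologically non-trivial, equality holds and each $\Sigma$ is systolic.

It follows that $\mu=W$ for every $p\in\operatorname{spt}T$. In particular the density is one everywhere, and $T$ is a smooth submanifold by Allard's theorem. Equality in the second inequality of \eqref{cone} shows that the radial field is tangent to $T$, so $T$ agrees with $\exp_p(T_pT)$ in $B_{\pi/2}(p)$. Equality in the first shows, on letting $r\to0$, that $T_pT$ contains the $\K$-line of each of its vectors. Hence $T$ is a projective subspace.
\end{proof}

The last lemma is a special case of Ohnita's computation of indices and nullities (\cite{Ohnita}).

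\begin{lema}\label{jacobi}
For $\Sigma\in G$ we have $I_\Sigma(v,v)=\int_\Sigma(|\nabla v|^2-m|v|^2)\geq0$, and $\ker I_\Sigma=T_\Sigma G$.
\end{lema}

\begin{proof}
The subspace $\Sigma$ is totally geodesic, and a plane spanned by a tangent and a normal vector has curvature one. This gives the formula for $I_\Sigma$.

For $\K\neq\OO$, normal fields correspond to maps $S^{d(k+1)-1}\to\K^{n-k}$ that are equivariant under the unit scalars. The operator $\nabla^*\nabla-m$ becomes $\Delta-(d(k+1)-1)$, where $\Delta$ is the non-negative Laplacian of the unit sphere. Equivariant maps are odd, so this operator is non-negative on them. Its kernel consists of the $\K$-linear maps, which form $T_\Sigma G$.

For $\K=\OO$, the subspace $\Sigma$ is an $8$-sphere of curvature $4$, and its normal bundle is a half-spin bundle. Lichnerowicz's formula gives $\nabla^*\nabla-8=D^2-64$, where $D$ is the Dirac operator. On a half-spin bundle of this sphere the least eigenvalue of $D^2$ is $64$, with multiplicity $16=\dim G$.
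\end{proof}

\end{document}
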